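# Clifford theory for 2-representations and the semiprimeness of smash products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a weakly fiat 2-category act on an abelian category, with no finiteness assumption on that category. We prove that every simple object lies in a finite orbit of simple objects and gives rise to a simple transitive 2-representation. In particular, finite tensor categories preserve finite length and fusion categories preserve semisimplicity. We deduce a positive answer, over every field, to the 1986 question of Cohen and Fischman: the smash product of a semiprime algebra with a semisimple Hopf algebra is semiprime. We also prove that, over a complex semisimple Lie algebra, the tensor product of any simple module with a finite-dimensional module has an essential socle of finite length.

## 1. Introduction

Mazorchuk and Miemietz [MM5, MM6] classified the simple transitive 2-representations of weakly fiat 2-categories with strongly regular cells, and the faithful isotypic ones in the $\mathcal J$-simple case. Later work treats Soergel bimodules [MMMTZ] and proves that simple algebras in finite tensor categories are exact [CSZ]. These results concern actions on categories described by finite-dimensional algebras. Many natural actions, such as those on all modules over an enveloping algebra or a comodule algebra, are not of this kind. We show that the required finiteness holds automatically around every simple object.

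Let $k$ be any field. Call a $k$-linear monoidal category $\mathcal C$ *weakly fiat* if:

- it is additive and idempotent complete;
- it has finite-dimensional morphism spaces and finitely many indecomposables up to isomorphism;
- every object has left and right duals.

The unit may be decomposable, so this includes the weakly fiat 2-categories of [MM6]. For indecomposables, write $F\le_J G$ if $G$ is a summand of some $F'FF''$. The equivalence classes are the *two-sided cells*.

An *action* on a $k$-linear abelian category $\mathcal A$ is a $k$-linear monoidal functor $\mathcal C\to\operatorname{End}_k(\mathcal A)$. We assume only that the subobjects of each object form a set. Let $\langle L\rangle$ be the full subcategory of subquotients of the objects $FL$, $F\in\mathcal C$.

**Theorem A.** *Let a weakly fiat category $\mathcal C$ act on $\mathcal A$, and let $L\in\mathcal A$ be simple. Among the two-sided cells containing some $F$ with $FL\ne0$ there is a greatest one, $\mathcal J$. Put $\Theta=\bigoplus_{F\in\mathcal J}F$. There is a finite set $\mathcal S\ni L$ of isomorphism classes of simple objects with the following properties.*

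1. *Let $S\in\mathcal S$. A simple object lies in $\mathcal S$ if and only if it is a quotient of some $FS$, and if and only if it is a subobject of some $FS$.*
2. *Every $FL$ has an essential semisimple subobject of finite length, and a semisimple quotient of finite length with superfluous kernel.*
3. *Every object of $\langle L\rangle$ has a finite filtration whose factors lie in $\mathcal S$ or are annihilated by $\Theta$.*
4. *$\Theta$ sends every short exact sequence in $\langle L\rangle$ to a split one.*
5. *The category $\operatorname{add}(\Theta L)$ is $\mathcal C$-stable, has exactly $|\mathcal S|$ indecomposables, and has no proper nonzero $\mathcal C$-stable ideal. If $\dim_k\operatorname{End}(L)<\infty$, it is a finitary simple transitive 2-representation.*

By (5), the finitary classification theorems apply to simple objects of arbitrary actions. For example, suppose that $k$ is algebraically closed, $\operatorname{End}(L)=k$, and all cells are strongly regular. Then $\operatorname{add}(\Theta L)$ is a cell 2-representation, by [MM6, Appendix].

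**Corollary B.** *Let a finite tensor category $\mathcal T$ act on $\mathcal A$, with $X\mapsto X\otimes M$ exact for every $M$. If $L$ is simple and $X\in\mathcal T$, then $X\otimes L$ has finite length. If $\mathcal T$ is semisimple, then $X\otimes L$ is semisimple.*

### Hopf algebra actions

Cohen and Fischman [CF] asked whether $A\#H$ is semiprime whenever $H$ is a semisimple Hopf algebra and $A$ is a semiprime $H$-module algebra. The principal known cases restrict either $H$ or $A$:

- $H$ is a group algebra [FM], its dual [CM], or semisolvable [MS];
- $A$ is noetherian [SV] or satisfies a polynomial identity [LM].

Stability of the Jacobson radical was proved for affine or algebraic PI algebras in characteristic zero [LMS]. The extension of the Bergman–Isaacs theorem [BI] from groups to semisimple Hopf algebras was left open in [BL]. See [Lo, Sk] for surveys. To my knowledge, all three problems have remained open in general.

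**Theorem C.** *Let $H$ be a finite-dimensional Hopf algebra over any field, and let $A$ be any $H$-module algebra.*

1. *Every simple $A\#H$-module has finite length over $A$.*
2. *If $H$ is cosemisimple, the Jacobson radical and the prime radical of $A$ are $H$-stable.*
3. *Let $H$ be semisimple. If $A$ has no nonzero nilpotent $H$-stable ideal, then $A\#H$ is semiprime. If $J(A)$ contains no nonzero $H$-stable ideal, then $A\#H$ is semiprimitive.*
4. *Let $H$ be semisimple, and allow $A$ to be nonunital. If $A^H$ is nilpotent, so is $A$. If $A^H$ satisfies a polynomial identity, so does $A$.*

### Lie algebras

**Theorem D.** *Let $\mathfrak g$ be a complex semisimple Lie algebra and $L$ any simple $\mathfrak g$-module.*

1. *For every finite-dimensional $V$, the module $V\otimes L$ has an essential socle of finite length.*
2. *The relation "$L'$ is a quotient of $V\otimes L$ for some finite-dimensional $V$" is an equivalence relation on simple modules.*
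3. *Let $\mathcal J$ be the greatest two-sided cell of projective functors not annihilating $L$. Then $\operatorname{add}\{FL:F\in\mathcal J\}$ is simple transitive.*

Part (1) was known in type $A$ [CCM], and for holonomic modules and some further cases [MMM]. Parts (2) and (3) were conjectured in [MMM, §§3.1–3.2] and proved there in type $A$. Stafford [St] showed that $V\otimes L$ can have infinite length. So the annihilated factors in Theorem A(3) cannot be omitted.

### Method

Section 3 reduces Theorem A to a finiteness statement. Its Perron–Frobenius argument adapts ideas from [MM5, KM, KMMZ], also used in [CSZ]. The main new step is the dimension count in Section 4, which proves finiteness when simple objects have only scalar endomorphisms. Section 5 removes that hypothesis. Sections 6 and 7 give the applications.

## 2. Conventions

Fix $T\in\mathcal C$ with $\mathcal C=\operatorname{add}T$. Write $F^*$ and ${}^*F$ for the duals that act as the right and left adjoints of $F$. Every $F$ acts exactly and preserves all colimits that exist.

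For simple objects, write $S\rightsquigarrow S'$ if $S'$ is a quotient of $TS$. Equivalently, $\operatorname{Hom}(FS,S')\neq0$ for some $F$. By adjunction, this also means that $S$ embeds in some $FS'$. The relation is reflexive and transitive.

An object of a Grothendieck category is *finitely generated* if it is not a directed union of proper subobjects. This property passes to finite sums and quotients. By Zorn's lemma, a nonzero finitely generated object has a simple quotient.

A ring is *semiprimary* if its radical is nilpotent and the quotient by the radical is semisimple artinian. If $\operatorname{End}(X)$ is semiprimary, then $\operatorname{add}X$ is Krull–Schmidt with nilpotent radical. The endomorphism ring of an object of finite length is semiprimary, by the lemmas of Fitting and Harada–Sai.

## 3. A splitting criterion

**Proposition 3.1.** *Let $\mathcal S$ be a finite nonempty set of pairwise nonisomorphic simple objects. Let $\mathbf S$ be their direct sum and put $\mathcal E=\operatorname{add}(T\mathbf S)$. Suppose that:*

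- (a) *$S\rightsquigarrow S'$ for all $S,S'\in\mathcal S$;*
- (b) *every nonzero quotient of an object of $\mathcal E$ has a quotient in $\mathcal S$;*
- (c) *$\operatorname{End}(T\mathbf S)$ is semiprimary.*

*Then Theorem A holds for every $L\in\mathcal S$, with this set $\mathcal S$.*

**Proof.** The category $\mathcal E$ is $\mathcal C$-stable and contains $\mathcal S$. By (a), the subquotients of its objects form $\langle L\rangle$.

*Step 1: the cell $\mathcal J$.* Call $F\in\mathcal C$ *inert* if $FT\mathbf S=0$, and *active* otherwise. Inert objects annihilate $\langle L\rangle$. They are closed under sums, summands, and multiplication by $\mathcal C$ on either side.

Let $V$ be a nonzero subobject or quotient of an object of $\mathcal E$. Then some $GV$ has a quotient in $\mathcal S$. For a quotient this is (b). For a subobject, take the adjoint of a nonzero map $V\to TS$. By (a), it follows that $\mathbf S$ is a quotient of some $G'V$. Consequently $FTV\ne0$ for every active $F$.

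Taking $V=F'T\mathbf S$ shows that $FTF'$ is active whenever $F$ and $F'$ are. Any two active cells therefore have an active upper bound, so there is a greatest active cell $\mathcal J$. Define $\Theta$ from this cell. Up to inert summands, both $G\Theta$ and $\Theta G$ lie in $\operatorname{add}\Theta$, for every $G$. Since $\Theta TV\neq 0$, we obtain
$$\Theta V\ne0\quad\text{for every nonzero subobject or quotient $V$ of an object of }\mathcal E.\tag{3.1}$$
In particular $\Theta L\ne0$, so $\mathcal J$ is the cell described in Theorem A.

The triangle identities make $F$ a summand of $FF^*F$ and $F^*$ a summand of $F^*FF^*$. Thus duality preserves cells, and $\Theta^*\cong\Theta$.

*Step 2: a positive eigenvector.* Let $F,F'\in\mathcal J$. Step 1 gives $FT\Theta L\ne0$, hence $F\Theta L\ne0$, hence $\Theta F\Theta L\ne0$. So $\Theta F\Theta$ has a summand in $\mathcal J$. Therefore $F'$ is a summand of some $G\Theta F\Theta G'$, and thus of $\Theta F\Theta$.

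Let $R$ be the real split Grothendieck ring of $\mathcal C$ modulo the inert classes, and put $\theta=[\Theta]$. On the ideal $\mathbb R\mathcal J$, the operator $x\mapsto\theta x\theta$ has a strictly positive matrix. Its Perron–Frobenius eigenspace is spanned by an element
$$e=\sum_{F\in\mathcal J}e_F[F],\qquad e_F>0.$$
Left and right multiplication by $\theta$ commute with this operator, so $\theta e=\lambda e$ and $e\theta=\lambda'e$. Since $e^2\neq0$, computing $e\theta e$ in two ways gives $\lambda=\lambda'$.

*Step 3: no nonzero $\mathcal C$-stable ideal of $\mathcal E$ lies in the radical.* A nonzero stable ideal contains a nonzero map $TS\to TS'$ with $S,S'\in\mathcal S$. It then contains the adjoint ${}^*TTS\to S'$, which is an epimorphism. Precomposing and using (a), we get an epimorphism $\alpha:GS'\to S'$ in the ideal. All the composites
$$\alpha\circ G\alpha\circ\cdots\circ G^{n-1}\alpha$$
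are epimorphisms onto $S'$. Hence the ideal is not nilpotent, whereas the radical is nilpotent by (c).

*Step 4: $\Theta$ splits morphisms of $\mathcal E$.* By Gaussian elimination, every morphism $f$ of $\mathcal E$ is isomorphic to $\mathrm{id}_U\oplus r$ with $r$ radical. The class $s(f)=[U]$ in the real split Grothendieck group of $\mathcal E$ is well defined, because it records the image of $f$ modulo the radical. We have
$$s(Gf)=[G]\,s(f)+s(Gr).$$

Fix $f$, and define a linear map $\varphi$ on $R$ by $\varphi([G])=s(Gf)$. Let $r_F$ be the radical part of $Ff$. Then
$$\lambda\varphi(e)=\varphi(\theta e)=\theta\varphi(e)+\delta,\qquad \delta=\sum_{F\in\mathcal J}e_F\,s(\Theta r_F).$$
Multiplying on the left by $e$ gives $e\delta=0$. The coefficients of $\delta$ are nonnegative, so (3.1) forces $\delta=0$. Thus every $\Theta r_F$ is radical.

Each $G\Theta r_F$ is a direct summand of a sum of copies of $\Theta r_F$, so it too is radical. By Step 3, $\Theta r_F=0$. Applying (3.1) to the image of $r_F$ gives $r_F=0$. Hence $\Theta f$ is isomorphic to the direct sum of an identity and a zero map.

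*Step 5: for every subobject $V\subseteq X\in\mathcal E$, the subobject $\Theta V$ is a summand of $\Theta X$.* Consider the maps $g:X\to Y$ in $\mathcal E$ that vanish on $V$. By Step 4, each $\Theta\ker g$ is a summand of $\Theta X$. Choose $g$ so that $\Theta\ker g$ has the fewest indecomposable summands, and put $W=\ker g$.

For any other such map $g'$, minimality applied to $(g,g')$ gives $\Theta(g'(W))=0$. By (3.1), $g'(W)=0$.

Suppose $\Theta V\ne\Theta W$. By (b), there is a nonzero map $\Theta W\to S$, with $S\in\mathcal S$, that vanishes on $\Theta V$. Extend it to $\Theta X$. The adjoint $X\to\Theta^*S$ vanishes on $V$ but not on $W$, a contradiction. So $\Theta V=\Theta W$.

Applying this to nested subobjects proves (4). It also shows that $\Theta V\in\mathcal E$ for all $V\in\langle L\rangle$.

*Step 6: assertions (1)–(3).* Let $\ell(V)$ be the number of indecomposable summands of $\Theta V$. By (4), $\ell$ is additive on short exact sequences in $\langle L\rangle$. It is positive on $\mathcal S$.

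If $\ell(V)>0$, the counit ${}^*\Theta\Theta V\to V$ is nonzero and its source lies in $\mathcal E$. By (b), its image $V'$ has a subobject $V''$ with $V'/V''\in\mathcal S$. Induction on $\ell$ proves (3).

Inside any nonzero subobject of $X\in\mathcal E$, choose a nonzero $V$ with $\ell(V)$ minimal. By (3.1), $\ell(V)>0$. In the construction above $\ell(V'')<\ell(V)$, so $V''=0$. Hence every nonzero subobject of $X$ contains a member of $\mathcal S$. By (b), every proper subobject lies in a maximal one. Semisimple subobjects and quotients of $X$ have length at most $\ell(X)$, and taking those of maximal length proves (2). These facts, together with (a) and (b), also prove (1).

*Step 7: assertion (5).* The category $\mathcal P=\operatorname{add}(\Theta L)$ is stable by Step 1. Its objects are projective in $\langle L\rangle$, by adjunction, (4), and $\Theta^*\cong\Theta$.

An indecomposable object of $\mathcal P$ has a local endomorphism ring and a quotient in $\mathcal S$. It is therefore the projective cover of that quotient. Every member of $\mathcal S$ is a quotient of some $G\Theta L$, by Step 1. So $\mathcal P$ has exactly $|\mathcal S|$ indecomposables.

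Let $f\neq0$ belong to a stable ideal of $\mathcal P$. By (3.1) and Step 4 applied to $f$, the ideal contains $\mathrm{id}_P$ for some $P\ne0$. Now $L$ is a quotient of some $GP$, so $\Theta L$ is a summand of $\Theta GP$. Hence the ideal is all of $\mathcal P$.

Finally, $\operatorname{Hom}(FL,GL)\cong\operatorname{Hom}({}^*GFL,L)$ is finite-dimensional over $\operatorname{End}(L)$ by (2). ∎

## 4. The dimension count

**Proposition 4.1.** *Suppose that $\mathcal A$ is a Grothendieck category in which every simple object has endomorphism ring $k$. Then every simple object $L$ belongs to a set $\mathcal S$ satisfying the hypotheses of Proposition 3.1.*

**Proof.** First, $FS$ is finitely generated when $S$ is simple. Indeed, suppose $FS=\bigcup V_i$ is a directed union. Then $F^*FS=\bigcup F^*V_i$, and the unit $S\to F^*FS$ lands in some $F^*V_i$. By adjunction the projection $FS\to FS/V_i$ is zero, so $V_i=FS$.

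Choose $p$ such that $TT$ is a summand of $T^{\oplus p}$, and put $q=\dim\operatorname{Hom}_{\mathcal C}(T,TT)$.

For simple $S$ and $S'$, a *system from $S$ to $S'$* is a linear subfunctor $\mathsf A$ of $F\mapsto\operatorname{Hom}(FS,S')$ such that $|\mathsf A|:=\dim\mathsf A(T)$ is finite. A system is determined by its value at $T$. Any finite set of maps generates a system.

For $a:FS\to S'$ and $b:GS'\to S''$, put
$$b*a=b\circ Ga:GFS\to S''.$$
Given systems $\mathsf A$ from $S$ to $S'$ and $\mathsf B$ from $S'$ to $S''$, let $\mathsf{BA}$ be the subfunctor generated by these products. This multiplication is associative, because $*$ is associative and natural in $F$ and $G$.

Since $\mathcal C=\operatorname{add}T$, the space $\mathsf{BA}(T)$ is spanned by the maps $(b*a)\circ\gamma_S$ with $a\in\mathsf A(T)$, $b\in\mathsf B(T)$ and $\gamma:T\to TT$. Nonzero $a$ and $b$ are epimorphisms, so $b*a\neq0$. For nonzero systems we therefore have
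$$0<|\mathsf{BA}|\le q\,|\mathsf A|\,|\mathsf B|,\qquad \dim\mathsf A(TT)\le p\,|\mathsf A|.\tag{4.1}$$

Simplicity gives a bound in the opposite direction. For finitely many pairwise nonisomorphic simple objects $S_i$, the map
$$\bigoplus_i\operatorname{Hom}(TS_i,S'')\otimes_k\operatorname{Hom}(TS,S_i)\xrightarrow{\ *\ }\operatorname{Hom}(TTS,S'')\quad\text{is injective.}\tag{4.2}$$
To see this, choose $m_i$ linearly independent maps $TS\to S_i$ for each $i$. The resulting map $TS\to\bigoplus S_i^{\oplus m_i}$ is an epimorphism. Otherwise its cokernel would map onto some $S_i$, and since $\operatorname{End}(S_i)=k$ this would give a linear relation. Applying $T$ and then $\operatorname{Hom}(-,S'')$ proves (4.2).

**Claim 1.** *If $S_0\rightsquigarrow S_1\rightsquigarrow\cdots\rightsquigarrow S_n$ are pairwise nonisomorphic, then $n\le pq+1$.*

Choose a nonzero system $\mathsf A_i$ from $S_{i-1}$ to $S_i$, and put $\mathsf A_{ij}=\mathsf A_j\cdots\mathsf A_{i+1}$ for $i<j$. By (4.2) and (4.1),
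$$\sum_{i=1}^{n-1}|\mathsf A_{0i}|\,|\mathsf A_{in}|\le\dim\mathsf A_{0n}(TT)\le p\,|\mathsf A_{0n}|.$$
By (4.1), each term on the left is at least $|\mathsf A_{0n}|/q>0$. Hence $n-1\le pq$.

**Claim 2.** *For every simple $S$, we have $\dim\operatorname{Hom}(TS,S)\le p$.*

It suffices to prove $|\mathsf B|\le p$ for every system $\mathsf B$ from $S$ to $S$ containing $\mathrm{id}_S$. The powers of $\mathsf B$ form an increasing chain. Put $b_i=|\mathsf B^i|$. For $i\ge2$, choose a complement $U_i$ of $\mathsf B^{i-1}(T)$ in $\mathsf B^i(T)$.

The sum of the $U_i$ is direct, so (4.2) embeds $\bigoplus_{i=2}^{n-1}\mathsf B^{n-i}(T)\otimes U_i$ in $\mathsf B^n(TT)$. Hence
$$\sum_{i=2}^{n-1}(b_i-b_{i-1})\,b_{n-i}\le p\,b_n.$$
By (4.1), $b_{n-i}\ge b_n/(qb_i)$. Letting $n$ grow, we get
$$\sum_{i\ge2}\left(1-\frac{b_{i-1}}{b_i}\right)\le pq.$$
Therefore the product $\prod_{i\ge2}b_{i-1}/b_i=\lim b_1/b_n$ is positive. The nondecreasing integers $b_n$ are thus eventually constant. For large $n$, (4.2) and (4.1) give $b_n^2\le p\,b_{2n}=p\,b_n$. So $|\mathsf B|\le b_n\le p$, proving the claim.

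By Claim 1, there is a simple $S_0$ with $L\rightsquigarrow S_0$ such that $S_0\rightsquigarrow S$ always implies $S\rightsquigarrow S_0$. Put $\mathcal S=\{S:S_0\rightsquigarrow S\}$. This set satisfies (a), so it is finite by Claim 1. It satisfies (b) because the objects $FS$ are finitely generated.

For $S,S'\in\mathcal S$, an epimorphism $TS'\to S$ embeds $\operatorname{Hom}(TS,S')$ in $\operatorname{Hom}(TTS',S')$. The latter is finite-dimensional by Claim 2. Hence $\operatorname{End}(T\mathbf S)\cong\operatorname{Hom}({}^*TT\mathbf S,\mathbf S)$ is finite-dimensional, which gives (c).

Proposition 3.1 now applies to $S_0$. Since $L$ embeds in some $FS_0$, assertion (1) shows that $L\in\mathcal S$. ∎

## 5. Proof of Theorem A

We may assume $\mathcal A=\langle L\rangle$, which is essentially small. We enlarge the category and the field, apply Proposition 4.1, and then verify the hypotheses of Proposition 3.1 in $\mathcal A$.

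### 5.1. Enlarging the category

Let $\mathcal B$ be an essentially small abelian category. Then $\operatorname{Ind}\mathcal B$ is a Grothendieck category, and $\mathcal B\to\operatorname{Ind}\mathcal B$ is exact and fully faithful. The objects of $\mathcal B$ are finitely presented there, and every object is a filtered colimit of them [KS, §8.6]. Actions extend to $\operatorname{Ind}\mathcal B$ by functoriality.

Simple objects of $\mathcal B$ remain simple, because every nonzero subobject receives a nonzero map from an object of $\mathcal B$. Every nonzero object of $\mathcal B$ has a simple quotient in $\operatorname{Ind}\mathcal B$. Dually, every nonzero object of $\mathcal A$ has a simple subobject in $\operatorname{Pro}\mathcal A=(\operatorname{Ind}\mathcal A^{\rm op})^{\rm op}$.

Take $\mathcal B$ to be the category of subquotients, in $\operatorname{Pro}\mathcal A$, of objects of $\mathcal A$. It is essentially small and $\mathcal C$-stable. Put $\mathcal G=\operatorname{Ind}\mathcal B$. The embedding $\mathcal A\to\mathcal G$ is exact and fully faithful, and it preserves simple objects and the action. Moreover,
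$$\text{every nonzero object of $\mathcal A$ is finitely generated in $\mathcal G$ and has a simple subobject there.}\tag{5.1}$$

### 5.2. Enlarging the field

Let $\kappa$ be an infinite cardinal bounding the number of morphisms in a skeleton of $\mathcal B$. Choose an algebraically closed field $K\supseteq k$ with $|K|>\kappa$.

Let $\mathcal G_K$ be the Grothendieck category of objects $X\in\mathcal G$ equipped with a $k$-algebra map $K\to\operatorname{End}(X)$. The idempotent completion $\mathcal C_K$ of $K\otimes_k\mathcal C$ is weakly fiat over $K$, equals $\operatorname{add}T$, and acts on $\mathcal G_K$.

**Lemma 5.1.** *Every simple object $S$ of $\mathcal G_K$ has endomorphism ring $K$.*

**Proof.** This is the Amitsur–Dixmier cardinality argument. Choose a nonzero map $X\to S$ with $X\in\mathcal B$. Then $K\otimes X\to S$ is an epimorphism, and $\operatorname{End}_{\mathcal G_K}(S)$ embeds $K$-linearly in $\operatorname{Hom}_{\mathcal G}(X,S)$.

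Given $\psi:X\to S$, pull this epimorphism back along $\psi$. Since $X$ is finitely generated, there is an epimorphism $\pi:Y\to X$ in $\mathcal B$ such that $\psi\pi$ lifts to
$$\operatorname{Hom}(Y,K\otimes X)=K\otimes\operatorname{Hom}(Y,X).$$
For fixed $\pi$, the maps $\psi$ with this property form a subspace of dimension at most $\kappa$. There are at most $\kappa$ choices of $\pi$. So the division algebra $\operatorname{End}_{\mathcal G_K}(S)$ has dimension at most $\kappa$ over $K$.

An element $t\notin K$ would be transcendental. The $|K|$ elements $(t-c)^{-1}$, $c\in K$, would then be linearly independent, which is impossible. ∎

The object $K\otimes L$ is finitely generated in $\mathcal G_K$, so it has a simple quotient $L'$. In $\mathcal G$, this is a nonzero direct sum $L^{(I)}$ of copies of $L$. By Lemma 5.1 and Propositions 4.1 and 3.1, Theorem A holds for $L'$. Denote the resulting data by $\mathcal S'$, $\mathcal J'$ and $\Theta'$.

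### 5.3. Descending the cell

In the rest of this section, $\Theta\in\mathcal C$ denotes the sum of those indecomposables of $\mathcal C$ that have a summand in $\mathcal J'$ over $K$. "Active" and "inert" refer to $L'$.

The group $\operatorname{Aut}(K/k)$ permutes the indecomposables of $\mathcal C_K$ and preserves $\le_J$. For indecomposable $F\in\mathcal C$, it acts transitively on the isomorphism classes of indecomposable summands of $F$ over $K$. Indeed, these correspond to the $k$-embeddings into $K$ of the centre of the division algebra $\operatorname{End}(F)/\mathrm{rad}$.

Thus every indecomposable summand of $\Theta$ over $K$ lies in some conjugate $\gamma\mathcal J'$. If that cell is active, then $\gamma\mathcal J'\le_J\mathcal J'$. This forces equality, because $\gamma$ is an automorphism of a finite poset.

Hence $\Theta$ and $\Theta'$ have the same indecomposable summands, apart from multiplicities and inert ones. We may therefore use $\Theta$ in assertions (3) and (4) for $L'$. Also $\Theta L\neq 0$.

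Call $V\in\mathcal G$ *null* if $\Theta V=0$. Null objects form a Serre subcategory $\mathcal N$, closed under direct sums. For $G\in\mathcal C$, each indecomposable summand of $\Theta G$ in $\mathcal C$ either occurs in $\Theta$ or is inert. An inert one annihilates $TL'$, and hence $TL$. So if a subquotient $V$ of some $FL$ is null, then so is every $GV$.

If $V$ is a nonzero subobject or quotient of $FL$, adjunction makes $L$ a quotient or subobject of some $GV$. Therefore
$$\text{no $FL$ has a nonzero null subobject or quotient in }\mathcal G.\tag{5.2}$$

### 5.4. Descending the simple objects

**Lemma 5.2.** *Each $S'\in\mathcal S'$ is semisimple in $\mathcal G$. Its simple summands are both subobjects and quotients of $TL$, and they lie in $\mathcal A$.*

**Proof.** By assertion (1) for $L'$, the object $S'$ is the image of an endomorphism of $TL'=(TL)^{(I)}$. The restriction of this endomorphism to some copy of $TL$ is nonzero and lands in a finite subsum. Its image is therefore a nonzero object of $\mathcal A$.

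By (5.1), the socle of $S'$ in $\mathcal G$ is nonzero. This socle is $K$-stable, so it equals $S'$.

A simple summand of $S'$ is a subobject and a quotient of $(TL)^{(I)}$, hence of $TL$. It is then the image of an endomorphism of $TL$, and so lies in $\mathcal A$. ∎

**Lemma 5.3.** *In $\mathcal G$, the object $TL$ has a finite filtration with simple or null factors.*

**Proof.** Put $\tau_0(X)=0$. Let $\tau_{i+1}(X)/\tau_i(X)$ be the sum of all simple subobjects and all null subobjects of $X/\tau_i(X)$. The $\tau_i$ are subfunctors of the identity of $\mathcal G$, so they commute with direct sums. In particular, $\tau_i(TL')=\tau_i(TL)^{(I)}$, and this subobject is $K$-stable.

By assertion (3) for $L'$ and Lemma 5.2, we have $\tau_m(TL')=TL'$ for some $m$. Hence $\tau_m(TL)=TL$.

By assertion (4) for $L'$, the inclusion $\Theta\tau_i(TL')\subseteq\Theta TL'$ splits. Passing to one component shows that $\Theta\tau_i(TL)$ is a summand of $\Theta TL$. So it is finitely generated.

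Consider a layer $\tau_{i+1}(TL)/\tau_i(TL)$ modulo its largest null subobject. This is a direct sum of non-null simple objects, and applying $\Theta$ gives a finitely generated object. The sum is therefore finite. ∎

Let $\mathcal S$ be the set of isomorphism classes of non-null simple subquotients of $TL$ in $\mathcal G$. It contains $L$ and is finite by Lemma 5.3. By assertion (3) for $L'$, each member is a subquotient of some $S'\in\mathcal S'$. By Lemma 5.2, each member lies in $\mathcal A$ and is both a subobject and a quotient of $TL$.

We now verify the hypotheses of Proposition 3.1 in $\mathcal A$.

(a) We have $S\rightsquigarrow L\rightsquigarrow S$ for every $S\in\mathcal S$.

(b) A nonzero quotient of an object of $\operatorname{add}(T\mathbf S)$ has a simple quotient in $\mathcal G$. This is a quotient of $TL$, so it belongs to $\mathcal S$ by (5.2). The quotient map lies in $\mathcal A$ by full faithfulness.

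(c) The object $T\mathbf S$ is both a subobject and a quotient of some $FL$. By (5.2), its endomorphism ring is unchanged on passing to $\mathcal G/\mathcal N$. There it has finite length by Lemma 5.3, so this ring is semiprimary.

Proposition 3.1 now gives Theorem A. ∎

## 6. Tensor categories and Hopf algebras

**Proof of Corollary B.** Let $P$ be a projective generator of $\mathcal T$. Projectives are closed under duals and under tensoring with arbitrary objects [EGNO]. Hence $\mathcal C=\operatorname{add}(\mathbf 1\oplus P)$ is weakly fiat.

Since $\mathbf 1$ is simple, the evaluation ${}^*\Theta\otimes\Theta\to\mathbf 1$ is an epimorphism. So $\Theta$ annihilates no nonzero object. By Theorem A(3), $P\otimes L$ has finite length. So does $X\otimes L$, because $X$ is a quotient of some $P^{\oplus n}$.

If $\mathcal T$ is semisimple, then $\mathcal C=\mathcal T$ and $\mathbf 1$ is a summand of ${}^*\Theta\otimes\Theta$. By Theorem A(4), every short exact sequence in $\langle L\rangle$ splits. ∎

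Let $H$ be a finite-dimensional Hopf algebra. Write $\sigma$ for the antipode of $H$ or of $H^*$; it is bijective. Let $B$ be a right $H$-comodule algebra with coaction $\rho$. Equivalently, $B$ is a left $H^*$-module algebra.

Finite-dimensional $H$-modules act on the category of all left $B$-modules by $M\mapsto M\otimes X$, with $B$ acting through $\rho$. Corollary B, applied with the reversed tensor product, gives
$$M\text{ simple}\ \Longrightarrow\ M\otimes X\text{ has finite length, and is semisimple if $H$ is.}\tag{6.1}$$

**Proposition 6.1.** *Let $H$ be semisimple. Then the Jacobson radical and the prime radical of $B$ are $H^*$-stable. For every nilpotent ideal $N$ of $B$, the space $H^*\cdot N$ is a nilpotent ideal.*

The passage from the Jacobson radical to the prime radical is due to [LMS]. We include a proof.

**Proof.** Let $b\in J(B)$, and write $\rho(b)=\sum b_i\otimes h_i$ with $(h_i)$ a basis of $H$. For simple $M$, the element $b$ annihilates $M\otimes H$ by (6.1). Applying it to $m\otimes1$ gives $b_im=0$ for all $i$. Hence all $b_i$ lie in $J(B)$, so $J(B)$ is stable.

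The space $H^*\cdot N$ is an ideal, because
$$(f\cdot y)b=\sum f_1\cdot\big(y(\sigma f_2\cdot b)\big),\qquad b(f\cdot y)=\sum f_2\cdot\big((\sigma^{-1}f_1\cdot b)y\big).$$
Suppose it is not nilpotent. For each $n$, choose $x_{n,1},\dots,x_{n,n}\in H^*\cdot N$ with nonzero product. Put
$$\widehat B=\prod_{n\ge1}M_{n+1}(B),\qquad \widehat N=\prod_{n\ge1}M_{n+1}(N),\qquad x=\Big(\sum_{j=1}^n x_{n,j}E_{j,j+1}\Big)_{n\ge1}.$$
Then $x$ is not nilpotent. Since $H^*$ is finite-dimensional, $x\in H^*\cdot\widehat N$.

Let $H^*$ act on $\widehat B[t]$ coefficientwise. The nilpotent ideal $\widehat N[t]$ lies in $J(\widehat B[t])$, which is stable by the first paragraph. Thus $1-xt$ is invertible in $\widehat B[t]$. This forces $x$ to be nilpotent, a contradiction.

Finally, let $I$ be the largest stable ideal contained in the prime radical of $B$. Then $B/I$ has no nonzero nilpotent stable ideal. By what we have just proved, it has no nonzero nilpotent ideal at all. So $I$ is the prime radical. ∎

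**Proof of Theorem C.** Put $B=A\#H$, with coaction $\mathrm{id}\otimes\Delta$.

(1) For a $B$-module $M$, consider the $B$-linear map
$$B\otimes_AM\to M\otimes H,\qquad b\otimes m\mapsto\sum b_0m\otimes b_1.$$
It is bijective, with inverse $m\otimes h\mapsto\sum h_2\otimes\sigma^{-1}(h_1)m$. Since $B$ is free as a right $A$-module, a strict chain of $A$-submodules of $M$ induces a strict chain of $B$-submodules of $M\otimes H$. Now apply (6.1).

(2) Apply Proposition 6.1 to $A$, viewed as a comodule algebra over the semisimple Hopf algebra $H^*$.

(3) An $H^*$-stable ideal $\mathfrak a$ of $B$ is a Hopf submodule of $A\otimes H$. The fundamental theorem of Hopf modules gives
$$\mathfrak a=(\mathfrak a\cap A)\#H.\tag{6.2}$$
The ideal $\mathfrak a\cap A$ is $H$-stable, because $h\cdot a=\sum h_1a\,\sigma(h_2)$ in $B$.

If $B$ has a nonzero nilpotent ideal, Proposition 6.1 gives a nonzero nilpotent stable ideal. By (6.2), $A$ then has a nonzero nilpotent $H$-stable ideal. This proves the first assertion.

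Likewise, $J(B)=I\#H$ for the $H$-stable ideal $I=J(B)\cap A$. For $a\in I$, the inverse of $1-a$ in $B$ is coinvariant, so it lies in $A$. Hence $I\subseteq J(A)$, which proves the second assertion.

(4) Now put $B=(k\oplus A)\#H$, and let $\Lambda\in H$ be the integral with $\varepsilon(\Lambda)=1$. Then $A\Lambda$ is a left ideal of $B$. Since $\Lambda a\Lambda=(\Lambda\cdot a)\Lambda$, we have
$$(A\Lambda)^{n+1}\subseteq A(A^H)^n\Lambda.$$
If $A^H$ is nilpotent, then $N=A\Lambda B$ is a nilpotent ideal. By Proposition 6.1 and (6.2), $H^*\cdot N=I\#H$ with $I$ nilpotent. This ideal contains $A\#\Lambda$, so $A\subseteq I$ is nilpotent.

Taking direct products shows that there is a single $n$ such that $(A^H)^2=0$ implies $A^n=0$ for every nonunital $H$-module algebra $A$. Bahturin and Linchenko [BL] proved that this is equivalent to the statement that every $H$-module algebra with PI invariants is PI; see also [Sk, §4]. ∎

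**Remark.** For a faithfully flat $H$-Galois extension $A\subseteq B$, Schneider's equivalence [Sc, Theorem I] gives $\mathfrak a=(\mathfrak a\cap A)B$ for every stable ideal $\mathfrak a$. So the same proof shows that $B$ is semiprime if $H$ is semisimple and $A$ is semiprime. This covers all crossed products with invertible cocycle.

## 7. Proof of Theorem D

We use the following facts about projective functors [BG]. The module $V\otimes L$ involves finitely many generalized central characters. For a finite set $\Xi$ of central characters, the projective functors between the corresponding blocks are closed under composition and under both adjoints. They are finite sums of indecomposables, of which there are finitely many, each with a local endomorphism ring.

Choose $\Xi$ to contain the central characters of $L$ and of $V\otimes L$. Let $T$ be the sum of the indecomposable projective functors for $\Xi$. Let $\mathcal A$ consist of the subquotients of finite sums of copies of $TL$. Let $\mathcal C$ be the category of these projective functors, modulo the natural transformations that vanish on $\mathcal A$.

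A natural transformation $F\to G$ of exact functors vanishes on $\mathcal A$ as soon as it vanishes on $TL$. Moreover,
$$\operatorname{Hom}(FTL,GTL)\cong\operatorname{Hom}(L,T^*F^*GTL)$$
is finite-dimensional, since $T^*F^*GTL$ is noetherian and $\operatorname{End}(L)=\mathbb C$. So $\mathcal C$ is weakly fiat. Its indecomposables are the indecomposable projective functors that do not vanish on $\mathcal A$.

Theorem A(2) gives (1). Theorem A(1) gives symmetry of the relation in (2), which is clearly reflexive and transitive. Theorem A(5) gives (3) for the projective functors attached to $\Xi$.

It remains to pass to all central characters. Let $\Xi\subseteq\Xi'$, and choose $F$ in the greatest cell for $\Xi'$ with $FL\ne0$. Some indecomposable summand of $F^*F$ does not annihilate $L$. It lies in the same cell and is an endofunctor of the block of $L$. Hence the greatest cell for $\Xi$ is the part of the greatest cell for $\Xi'$ supported on $\Xi$. Any two morphisms involve only finitely many central characters, so simple transitivity passes to the union. ∎

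By [CCM, §3.3], part (1) has a consequence for any finite-dimensional complex Lie superalgebra with even part $\mathfrak g$: every simple supermodule is a quotient of a module induced from a simple $\mathfrak g$-module.
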